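\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs,array,enumitem}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\FB}{\operatorname{FB}}
\newcommand{\GFT}{\operatorname{GFT}}
\newcommand{\spn}{\operatorname{span}}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\one}{\mathbf 1}
\newcommand{\eu}{\mathrm e}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\cM}{\mathcal M}
\title{From Bilateral Offers to Many-to-Many Markets:\\
Gains from Trade under Gross Substitutes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider markets in which every buyer and every seller has a private
gross-substitutes valuation over sets of trading partners. Valuations are
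independent across agents, but the entries of one valuation may be
arbitrarily correlated. We show that posted prices, set by the traders
themselves, recover a constant share of the first-best gains from trade.
A randomly chosen side posts prices and supply constraints, and the other
side shops in random order. In every equilibrium, every coalition earns at
least $1/9$ of the gains it could create alone under complete information.
For one-to-one markets the factor is $1/6$ under any arrival order, and no
factor above $1/(1+\eu)$ holds for all orders. The guarantee fails for
submodular valuations. It also fails, even in the best equilibrium, when a
single buyer and seller can choose among many goods.
\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}
Suppose that one agent can supply a good at cost $c$ and another values it at
$v$. A sale adds $v-c$ to their joint utility. This amount is its \emph{gains
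from trade} (GFT). A market contains many such opportunities, and they
interact. A firm's value for a worker depends on whom else it hires, and a
supplier's cost of serving a customer depends on its other orders. The
\emph{first best} $\FB$ is the expected gain from the best set of trades when
all preferences are known.

With private preferences, no voluntary and unsubsidized mechanism reaches
$\FB$ in general, even for one pair of agents~\cite{MS83}. One pair can,
however, toss a coin and let the winner name a price. This
\emph{random-offerer} mechanism obtains a constant fraction of
$\FB$~\cite{DMSW22}, in fact at least $1/\eu$~\cite{BWZ26}.

Liu, Qin, and Wang~\cite{LQW26} show that guarantees for the optimal
bilateral mechanism pass without loss to matching markets with scalar types.
They ask which other market mechanisms can inherit bilateral bounds.
Bergemann, Cai, Wang, Wu, and Xu~\cite{BCWWX26} obtain the optimal factor
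$1/2$ for additive multidimensional types. Both results concern a central
mechanism computed from the priors, and the second is a duality argument that
does not describe the mechanism. The offering guarantees for multidimensional
types in \cite{CGMZ21,BRTW26,RTZ26} assume a single agent on one side and
independence across items. This leaves a basic question about markets:
\begin{quote}
Can the traders' own posted prices recover a constant share of first best
when both sides have many agents with combinatorial, correlated values?
\end{quote}
We prove that they can when agents have gross-substitutes valuations over
their trading partners. This is the standard condition for competitive
equilibrium in matching markets with money~\cite{KC82,GS99}.

\subsection{Main Results}
A market is a bipartite graph $G=(B,S,E)$ without parallel edges. Each edge
is a potential trade. Agent $a$ has a private valuation $f_a$ on subsets of
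her incident edges $E_a$; a seller's valuation is the negative of her cost.
The valuations are bounded, independent across agents, and satisfy gross
substitutes. Their distributions are otherwise arbitrary. Examples include
assignment markets, the labor markets of Kelso and Crawford~\cite{KC82}, and
markets with private matroid constraints or convex production costs.

The \emph{posted-offer market} has three steps.
\begin{enumerate}[itemsep=1pt]
\item A fair public coin makes one side the \emph{proposers} and the other
the \emph{responders}.
\item Simultaneously, each proposer posts a price for each of her edges and a
matroid that limits which edges may be accepted together. ``While supplies
last'' is the simplest such limit.
\item Responders arrive in uniformly random order. Each takes her favorite
set of the offers still open to her, with ties resolved by a fixed rule.
\end{enumerate}
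These rules use no information about the priors, and every payment passes
directly between two traders. On one edge they are the random-offerer
mechanism. An \emph{equilibrium} is a Bayes--Nash equilibrium among the
proposers for each outcome of the coin.

Let $U_a$ be agent $a$'s expected utility, so that $\GFT=\sum_aU_a$. For a set
$N$ of agents, let $E[N]$ be the edges with both endpoints in $N$, and put
\[
 \FB(N)=\E\Bigl[\max_{X\subseteq E[N]}\sum_{a\in N}f_a(X\cap E_a)\Bigr].
\]
Thus $\FB=\FB(B\cup S)$.

\begin{theorem}[Gross-Substitutes Markets]\label{thm:main}
In every equilibrium of the posted-offer market, every set $N$ of agents
satisfies
\[
 \sum_{a\in N}U_a\ \ge\ \tfrac19\,\FB(N).
\]
In particular, $\GFT\ge\FB/9$.
\end{theorem}

The equilibrium payoffs therefore lie in an approximate core of the game
whose coalitions have complete information. The constant does not depend on
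the number of agents, their capacities, or the number of types. The proof also
covers approximate equilibria, no-regret play, and discrete prices
(Section~\ref{sec:completion}). The graph need not even have two sides.

\begin{corollary}[General Networks]\label{cor:network}
Let $G$ be any simple graph. Give each agent her role by a separate fair
public coin, and allow only edges between opposite roles. Every equilibrium
has $\GFT\ge\FB/18$.
\end{corollary}
\begin{proof}
A role assignment and its reverse form a posted-offer market on one cut of
$G$. By Theorem~\ref{thm:main}, they obtain $1/9$ of the first best of that
cut. Total surplus is submodular in the set of trades, and each optimal trade
crosses the cut with probability $1/2$. By \eqref{eq:linear} below, the cut
retains at least $\FB/2$ in expectation.
\end{proof}

A market is \emph{one-to-one} if each agent can execute at most one trade.
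Each agent still has a private, correlated vector of partner-specific values.

\begin{theorem}[One-to-One Markets]\label{thm:one}
In one-to-one markets, Theorem~\ref{thm:main} holds with factor $1/6$, even if
each side arrives in an arbitrary fixed and public order. With such orders,
no factor above $1/(1+\eu)$ is valid, even for total GFT.
\end{theorem}

Since $1/(1+\eu)<1/\eu$, competition among posted offers can cause a loss
beyond the bilateral one, in contrast to the second best~\cite{LQW26}.
The extra loss is at most a constant factor. Our last result shows that
neither structural hypothesis of Theorem~\ref{thm:main} can be dropped.

\begin{theorem}[Limits of Posted Prices]\label{thm:limits}
Fix $\epsilon>0$.
\begin{enumerate}[label=(\roman*),itemsep=1pt]
\item Some market with deterministic submodular valuations has an equilibrium
with $\GFT<\epsilon\FB$.
\item Some one-to-one market with one buyer, one seller, parallel edges, and
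independent finite priors has $\GFT<\epsilon\FB$ in every equilibrium.
\end{enumerate}
\end{theorem}

Thus correlation among an agent's values for different partners costs posted
prices only a constant factor. Correlation among the alternatives available
to one pair can cost an unbounded factor.

\subsection{Technical Overview}
We bound first best by giving each agent a scalar threshold on each of her
edges. Total surplus is at most the agents' indirect utilities at these
thresholds, plus one residual bilateral problem for each edge. The bilateral
offering inequality bounds each residual problem by two monopoly profits. The
task is to choose thresholds for which equilibrium utilities cover both the
indirect utilities and the \emph{sum} of all these profits.

There are two obstacles. First, a proposer's sales use up her capacity, and
responders may accept her offers more often than the thresholds predict. We
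minimize a convex potential to obtain thresholds and a matroid with the
following property: any feasible set of sales already earns enough to replace
the profit on every offer it closes. The proof uses the discrete convexity of
gross substitutes.

Second, a proposer who wins a customer leaves a competitor with unsold
supply. That supply can then take away her later customers, so the outside
options in equilibrium need not be the ones she faces after deviating. We let
her approach only a random subset of responders, and compare the deviation
with a run from which this whole subset is absent. Substitutability orders the
two runs. Under random arrivals, the second run is distributed as the
equilibrium run on a slower clock, so equilibrium utilities pay for its
outside options.

\subsection{Related Work}
Table~\ref{tab:comparison} lists the closest guarantees against first best.
They have better constants where they apply. Some also allow market-wide
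downward-closed constraints or parallel trades, which our positive results
do not.

\begin{table}[htbp]
\centering
\begin{tabular}{@{}>{\raggedright\arraybackslash}p{.24\linewidth}
>{\raggedright\arraybackslash}p{.37\linewidth}
>{\raggedright\arraybackslash}p{.33\linewidth}@{}}
\toprule
Setting & Previous Results & This Paper\\
\midrule
Matching, scalar types
& $1/2$ for second best~\cite{BLWZ26,LQW26}; $1/\eu$ for generalized
offering~\cite{BWZ26}
& $1/6$ when each trader sets her own prices\\
\addlinespace
Unit-demand buyers, single-item sellers
& $1/4$ in dominant strategies for one buyer with independent
values~\cite{BLWZ26}
& $1/6$ for many buyers, each with correlated values\\
\addlinespace
Many-to-many, multidimensional
& Existence of a $1/2$-efficient mechanism for additive values and public
constraints~\cite{BCWWX26}
& $1/9$ by posted prices for private gross substitutes on both sides\\
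\bottomrule
\end{tabular}
\caption{The earlier mechanisms are truthful and depend on the priors. The
new bounds hold in every equilibrium of a game whose rules do not.}
\label{tab:comparison}
\end{table}

The analysis of random offerer began with Deng, Mao, Sivan, and
Wang~\cite{DMSW22} and was sharpened in \cite{Fei22,Jo26,BWZ26}. We use the
profit inequality of Bei, Wu, and Zhou~\cite{BWZ26} as our only bilateral
input. The bilateral second-best ratio is $1/2$~\cite{LQRW26}. Generalized
offering mechanisms~\cite{BCWZ17} maximize the joint profit of a whole side.
Babaioff, Rubinstein, Tan, and Wang~\cite{BRTW26} compare them with first best
by decomposing the optimal matching into bilateral problems, as do
\cite{LQW26,BWZ26}. Prices in those decompositions depend on other agents'
reports, so an individual proposer cannot post them.

Rubinstein, Tan, and Zhou~\cite{RTZ26} obtain constant factors for one additive
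seller and XOS buyers with independent items. For revenue, correlation is
known to defeat simple pricing~\cite{HN19}. Theorem~\ref{thm:limits}(ii) gives
a counterpart for GFT, in which prices must fail for both sides at once.

Classical efficiency results for double auctions take a large-market
limit~\cite{RSW94,CS06}. Bounding equilibrium welfare through unilateral
deviations follows the price-of-anarchy literature~\cite{ST13}. Durvasula and
Roughgarden~\cite{DR26} study equilibrium GFT, including random-proposer
mechanisms, in markets for lemons.

The idea that a sale should pay for the opportunities it removes comes from
prophet inequalities~\cite{KW12,FGL15}. Static prices combined with a stricter
matroid appear in \cite{CHMS10,FSZ16}. Closest to
Lemma~\ref{lem:balance} are the principal-partition prices of Kalantarzadeh
and Pashkovich~\cite{KP26} and of MacRury, Nuti, and Vondr\'ak~\cite{MNV26}.
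That lemma carries their balance between prices and surpluses from matroid
constraints to gross-substitutes valuations.

\paragraph{Organization.}
Section~\ref{sec:model} gives the model and the cited tools.
Section~\ref{sec:reduction} reduces first best to bilateral profits and
constructs the thresholds. Sections~\ref{sec:gs}, \ref{sec:one},
and~\ref{sec:limits} prove Theorems~\ref{thm:main}, \ref{thm:one},
and~\ref{thm:limits}. Section~\ref{sec:conclusion} lists open questions.

\section{Preliminaries}\label{sec:model}
For a vector $x$, write $x(T)=\sum_{e\in T}x_e$. The symbols $\wedge,\vee$
denote coordinatewise minimum and maximum, $\one_T$ is an indicator vector,
and $\one$ is the all-ones vector. Edges are written $e$, and Euler's number
is $\eu$.

\paragraph{Valuations.}
Fix $H<\infty$. A valuation $f$ takes values in $[-H,H]\cup\{-\infty\}$, has
$f(\emptyset)=0$, and is finite on singletons. The value $-\infty$ marks an
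infeasible set. Priors are arbitrary Borel distributions over valuations.
We use the exchange definition of \emph{gross substitutes}~\cite{FY03}: for
all $X,Y$ and $e\in X\setminus Y$,
\begin{equation}\label{eq:exchange}
 f(X)+f(Y)\le\max\Bigl\{f(X-e)+f(Y+e),\
 \max_{d\in Y\setminus X}\bigl[f(X-e+d)+f(Y+e-d)\bigr]\Bigr\}.
\end{equation}
Taking $Y=\emptyset$ shows that subsets of feasible sets are feasible. The
\emph{indirect utility}
\[
 f^*(x)=\max_T\{f(T)-x(T)\}
\]
is nonnegative and nonincreasing. A maximizing set is \emph{demanded} at $x$.
The next facts are standard; see \cite[Chapters~6--8]{Mur03}, where
\eqref{eq:exchange} is called M$^\natural$-concavity.

\begin{lemma}[Gross Substitutes]\label{lem:gs}
Let $f$ satisfy \eqref{eq:exchange}.
\begin{enumerate}[label=(\roman*),itemsep=1pt]
\item The function $f$ is submodular.
\item A feasible set is demanded if adding, deleting, or swapping one element
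does not increase its utility.
\item For all price vectors $p,q$ and all $\lambda\ge0$,
\begin{equation}\label{eq:lnat}
 f^*\bigl((p-\lambda\one)\vee q\bigr)+f^*\bigl(p\wedge(q+\lambda\one)\bigr)
 \le f^*(p)+f^*(q).
\end{equation}
At $\lambda=0$, this says that $f^*$ is submodular.
\end{enumerate}
\end{lemma}

We also use an elementary property of a submodular function $g$ with
$g(\emptyset)=0$ and a maximizer $X$. Within $X$, every marginal value of $e$
is at least $g(X)-g(X-e)\ge0$. Hence $g$ is nondecreasing on subsets of $X$.
Its marginal values $\mu_e\ge0$ along any ordering of $X$ satisfy
\begin{equation}\label{eq:linear}
 \mu(X)=g(X),\qquad g(T)\ge\mu(T)\quad(T\subseteq X).
\end{equation}

\paragraph{Offers and Equilibria.}
A proposer's \emph{offer} consists of prices $p\in\R^{E_a}$ and a matroid on
$E_a$. The responder pays the price to the proposer, so a buyer normally posts
negative prices. In either direction we call an accepted edge a \emph{sale}.
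A proposer with sales $T$ has utility $f(T)+p(T)$. An edge is \emph{open} when
its responder arrives if the proposer's earlier sales do not span it. A
proposer \emph{withholds} an edge by making it a loop. Since a responder takes
at most one edge from each proposer, sales always form an independent set.

A responder with open edges $A$ takes the set $C(A)\subseteq A$ maximizing
$f(T)-p(T)$. Ties go to the largest value of $\sum_{e\in T}2^{i(e)}$, for a
fixed numbering $i$ of the edges. Write $u(A)$ for her utility. At fixed
prices, any $A\subseteq A'$ satisfy
\begin{equation}\label{eq:choice}
 C(A')\cap A\subseteq C(A),\qquad
 C(A)=C(A')\ \text{ if }C(A')\subseteq A.
\end{equation}
The second statement is immediate. If $e$ violated the first, apply
\eqref{eq:exchange} to $X=C(A')$ and $Y=C(A)$. The exchanged sets lie in $A'$
and $A$. Together they have the same price and tie score as $X$ and $Y$, and
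no smaller value. This contradicts the unique optimality of both choices.

A strategy maps a proposer's valuation to a distribution over offers. Fix any
strategy profile. Let $R_a$ be $a$'s expected utility when her side responds.
Let $P_a(f)$ be the supremum of the expected utilities she can obtain as a
proposer with valuation $f$, and put $P_a=\E[P_a(f_a)]$. In equilibrium her
strategy attains this supremum, so
\begin{equation}\label{eq:utility}
 U_a=(P_a+R_a)/2.
\end{equation}
No responder accepts a price above $H$. Proposer utilities are therefore
bounded above, and all utilities are integrable in equilibrium.

\paragraph{The Bilateral Inequality.}
For a real random variable $Y\le H$, define the \emph{monopoly profit}
\[
 m_Y(x)=\max_{p\ge-x}\,(x+p)\Pr[Y\ge p].
\]
Upper semicontinuity ensures that the maximum is attained. The function $m_Y$
is continuous and nondecreasing, vanishes for $x\le-H$, and is positive for
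large $x$. Increasing $Y$ can only increase it.

\begin{lemma}[Bei, Wu, and Zhou~\cite{BWZ26}]\label{lem:bilateral}
For independent real random variables $X,Y\le H$,
\[
 \E[(X+Y)_+]\le\frac{\eu}{2}\bigl(\E[m_Y(X)]+\E[m_X(Y)]\bigr).
\]
\end{lemma}
The cited result bounds bilateral first best by $\eu/2$ times the sum of the
two optimal offering profits, for independent nonnegative integrable values
and costs. To obtain the form above, truncate $X$ and $Y$ from below at $-H$,
which changes no term. Then take value $H+Y$ and cost $H-X$.

\section{The Bilateral-to-Market Reduction}\label{sec:reduction}
This section makes no use of equilibrium or of the arrival order. It first
bounds first best in terms of two threshold vectors per agent. It then
develops one kind of threshold for proposing and another for responding.

\subsection{Composing Bilateral Inequalities}
\begin{theorem}[Threshold Bound]\label{thm:compose}
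For each agent $a$, let $Y_a\le H\one$ be a random vector in $\R^{E_a}$,
jointly distributed with $f_a$. Let $x_a\in\R^{E_a}$ be a measurable function
of $f_a$. For $e=\{a,b\}$ put $m_{a,e}=m_{Y_{b,e}}$. Then every set $N$ of
agents satisfies
\[
 \FB(N)\le\sum_{a\in N}\E\Bigl[f_a^*(Y_a)+f_a^*(x_a)
       +\frac{\eu}{2}\sum_{e\in E_a}m_{a,e}(x_{a,e})\Bigr].
\]
\end{theorem}
\begin{proof}
The right side depends only on the separate laws of the pairs $(f_a,Y_a)$.
We may therefore draw these pairs independently across agents, which preserves
the product prior. Put $y_a=x_a\wedge Y_a$. For any $X\subseteq E[N]$,
\[
 \sum_{a\in N}f_a(X\cap E_a)
 \le\sum_{a\in N}f_a^*(y_a)+\sum_{e=\{a,b\}\in E[N]}(y_{a,e}+y_{b,e})_+.
\]
Since $f_a^*$ is submodular and nonnegative,
$f_a^*(y_a)\le f_a^*(Y_a)+f_a^*(x_a)$. The two thresholds on an edge are
independent. Lemma~\ref{lem:bilateral} and both monotonicities of the monopoly
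profit give
\[
 \E[(y_{a,e}+y_{b,e})_+]\le
 \frac{\eu}{2}\,\E\bigl[m_{a,e}(x_{a,e})+m_{b,e}(x_{b,e})\bigr].
\]
Summing proves the theorem.
\end{proof}

\subsection{Constructing Balanced Offers}
The next lemma supplies a proposer's thresholds together with her matroid. In
its application, $w_e$ will be proportional to the monopoly profit on $e$.

\begin{lemma}[Balanced Offers]\label{lem:balance}
Let $f$ be a gross-substitutes valuation. For each edge $e$, let
$w_e:\R\to[0,\infty)$ be continuous and nondecreasing, zero near $-\infty$,
and not identically zero. There are a vector $x$ and a matroid $\cM$ such that
\begin{align}
 f^*(x)&=\sum_e w_e(x_e),\label{eq:balance-total}\\
 f(T)-x(T)&\ge\sum_{e\in\spn(T)}w_e(x_e)
 \qquad\text{for every independent set $T$ of $\cM$.}\label{eq:balance-span}
\end{align}
\end{lemma}
\begin{proof}
Consider the finite continuous function
\[
 \Psi(x)=\int_0^\infty f^*(x+\lambda\one)\dd\lambda
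          +\sum_e\int_{-\infty}^{x_e}w_e(s)\dd s.
\]
Its first term is at least $\frac12(f(\{e\})-x_e)_+^2$ for each $e$. Its
second term diverges if any $x_e\to+\infty$. Both are nonnegative, so $\Psi$
has a minimizer $x$. We take the lexicographically least one, which is a Borel
function of $f$. The derivative of $\Psi(x+t\one)$ at $t=0$ is
$-f^*(x)+\sum_ew_e(x_e)$. It vanishes, proving \eqref{eq:balance-total}.

Let $r(A)$ be the largest value of $|A\cap X|$ over sets $X$ demanded at $x$.
For all sufficiently small $t>0$ and all $A$,
\begin{equation}\label{eq:rank}
 f^*(x-t\one_A)=f^*(x)+t\,r(A).
\end{equation}
Submodularity of $f^*$ makes $r$ submodular. Also $r(\emptyset)=0$, and adding
an element raises $r$ by zero or one. Thus $r$ is the rank function of a
matroid $\cM$. Its independent sets are the subsets of demanded sets.

Fix an independent set $T$, let $F=\spn(T)$, and take $t$ as in
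\eqref{eq:rank}. For $\lambda\ge0$ write $y=x+\lambda\one$. Apply
\eqref{eq:lnat} with $p=y-t\one_T$ and $q=x-t\one_F$:
\[
 f^*(x-t\one_T)+f^*(y-t\one_F)\le f^*(y-t\one_T)+f^*(x-t\one_F).
\]
The first and last terms agree because $r(T)=r(F)$. Hence
\begin{equation}\label{eq:span-shift}
 f^*(y-t\one_F)\le f^*(y-t\one_T).
\end{equation}

Next put $h(\lambda)=\max_{A\subseteq T}\{f(A)-x(A)-\lambda|A|\}$. Let $y'$
be obtained from $y$ by raising all prices outside $T$. Submodularity at the
vectors $y$ and $y'-t\one_T$ gives
\[
 f^*(y-t\one_T)-f^*(y)\le f^*(y'-t\one_T)-f^*(y').
\]
If the raised prices are large enough, the right side is
$h(\lambda-t)-h(\lambda)$. Combine this with \eqref{eq:span-shift} and
integrate over $\lambda\ge0$. Since $h$ eventually vanishes, minimality of $x$
yields
\[
 0\le\Psi(x-t\one_F)-\Psi(x)
 \le\int_{-t}^0h(\lambda)\dd\lambda
       -\sum_{e\in F}\int_{x_e-t}^{x_e}w_e(s)\dd s.
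\]
Dividing by $t$ and letting $t\downarrow0$ gives
$h(0)\ge\sum_{e\in F}w_e(x_e)$. Finally, $f-x$ is nondecreasing on subsets of
a demanded set, so $h(0)=f(T)-x(T)$.
\end{proof}

Inequality \eqref{eq:balance-span} holds for \emph{every} independent set.
The proposer will therefore need no control over which responders accept, or
over the correlation among their decisions.

\subsection{Capping Reservation Prices}
A responder's thresholds come from the alternatives available to her. Fix her
valuation $f$ and a set $A$ of open edges with prices $p$. For each of her
edges $e$, open or not, define the \emph{reservation price}
\begin{equation}\label{eq:reservation}
 z_e=\max_{T\subseteq A-e}\{f(T+e)-p(T)\}-u(A-e).
\end{equation}
It is finite, and submodularity gives $z_e\le f(\{e\})\le H$.

\begin{lemma}[Reservation Prices]\label{lem:reservation}
We have $f^*(z)\le u(A)$. Moreover, suppose that $e$ is offered at a price
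below $z_e$, together with any subset of $A-e$ at prices $p$. Then the
responder takes $e$.
\end{lemma}
\begin{proof}
Let $X=C(A)$. For $e\in X$, testing $T=X-e$ in \eqref{eq:reservation} gives
$z_e\ge p_e$. For $e\notin X$ we have $u(A-e)=u(A)$, and hence
\[
 f(T+e)-p(T)-z_e\le u(A)\qquad(T\subseteq X).
\]
Let $p'$ equal $p$ on $X$ and $z$ elsewhere. At prices $p'$, no addition or
swap improves $X$, by the last display. No deletion improves it, by the choice
of $X$. Lemma~\ref{lem:gs}(ii) gives $f^*(p')=u(A)$, and $z\ge p'$ proves the
first claim.

If all of $A-e$ is open and $e$ costs less than $z_e$, every optimal set
contains $e$. By \eqref{eq:choice}, she still takes $e$ when other edges are
removed.
\end{proof}

A reservation price might be high only when the proposer has already sold
out. We guard against this by capping each coordinate at a quantile. The cost
of doing so is bounded under any dependence among coordinates.

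\begin{lemma}[Quantile Caps]\label{lem:cap}
Fix a gross-substitutes valuation $f$ and $\eta\in(0,1)$. Let $Z$ be a random
price vector, and let $q$ be a fixed vector with $\Pr[Z_e\le q_e]\ge\eta$ for
every $e$. Then $\E[f^*(Z\wedge q)]\le\E[f^*(Z)]/\eta$.
\end{lemma}
\begin{proof}
Let $X$ be demanded at $q$, and put $T=\{e\in X:Z_e\le q_e\}$. Then
$f^*(Z\vee q)\ge f(T)-q(T)$. Applying \eqref{eq:linear} to $f-q$ gives
$\E[f^*(Z\vee q)]\ge\eta f^*(q)$. By submodularity and monotonicity of $f^*$,
\begin{align*}
 \E[f^*(Z\wedge q)]&\le\E[f^*(Z)]+f^*(q)-\E[f^*(Z\vee q)]\\
 &\le\E[f^*(Z)]+(1/\eta-1)\,\E[f^*(Z\vee q)]\le\E[f^*(Z)]/\eta.\qedhere
\end{align*}
\end{proof}

\section{Bounds for Gross-Substitutes Markets}\label{sec:gs}
Fix any strategy profile and parameters $\sigma,\eta\in(0,1)$. Put
$\kappa=1/(1-\eta)$. We carry out the following construction once for each
outcome of the coin. Every agent then has a vector $Y_a$ from responding and a
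vector $x_a$ from proposing.

\subsection{The Reference Run}
Generate the order from independent uniform arrival times $t_b\in[0,1]$.
Independently \emph{mark} each responder with probability $\sigma$. In the
\emph{reference run}, proposers follow their strategies, unmarked responders
are served as usual, and marked responders take nothing.

For every responder $b$, marked or not, let $A_b$ be her open edges at time
$t_b$ in this run. Let $Z_b$ be the resulting vector \eqref{eq:reservation}.
Let $q_{b,e}=q_{b,e}(f_b)$ be the least $\eta$-quantile of $Z_{b,e}$ given
$f_b$, so that
\[
 \Pr[Z_{b,e}\le q_{b,e}\mid f_b]\ge\eta,\qquad
 \Pr[Z_{b,e}\ge q_{b,e}\mid f_b]\ge1-\eta.
\]
Define $Y_b=Z_b\wedge q_b$, and define $m_{a,e}$ as in
Theorem~\ref{thm:compose}.

\begin{lemma}[Responder Bound]\label{lem:responder}
Every responder satisfies
$\displaystyle\E[f_b^*(Y_b)]\le\frac{R_b}{\eta(1-\sigma)}$.
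\end{lemma}
\begin{proof}
Let $g(t)\ge0$ be $b$'s expected utility in the actual market when $t_b=t$.
Given $t_b=t$, each other responder is served before her in the reference run
independently with probability $(1-\sigma)t$. Those responders come in
uniformly random order. This is also the law of her predecessors in the actual
market given $t_b=(1-\sigma)t$. Valuations and offers are independent of times
and marks, so
\[
 \E[u(A_b)]=\int_0^1g((1-\sigma)t)\dd t\le\frac{R_b}{1-\sigma}.
\]
Lemma~\ref{lem:reservation} gives $f_b^*(Z_b)\le u(A_b)$. Apply
Lemma~\ref{lem:cap} conditionally on $f_b$ and average.
\end{proof}

The reference run also limits the competition faced by a deviating proposer.
A \emph{deviation run} for proposer $a$ replaces her offer and serves all
responders. It keeps the arrival times, the responders' valuations, and the
other offers from the reference run.

\begin{lemma}[Comparison of Runs]\label{lem:comparison}
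Suppose that, before $b$ arrives in the deviation run, $a$ has sold to no
responder who is served in the reference run. Then every edge from another
proposer that is open to $b$ in the deviation run belongs to $A_b$.
\end{lemma}
\begin{proof}
We claim that until $b$ arrives, the sales of each proposer $\ell\ne a$ in the
deviation run span her sales in the reference run. This holds initially. It is
preserved by a responder who is served only in the deviation run.

Consider a responder served in both runs. Let $A'$ be her open edges in the
reference run. Let $A$ be her open edges in the deviation run, excluding the
edge from $a$. By induction $A\subseteq A'$, and prices agree on $A$. She does
not buy from $a$, so she takes $C(A)$ in the deviation run. Take any edge of
$C(A')$ from a proposer $\ell\ne a$. If it lies outside $A$, it is already
spanned in the deviation run. Otherwise it belongs to $C(A)$ by
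\eqref{eq:choice}. This proves the claim. Hence every edge of another proposer
that is closed to $b$ in the reference run is closed in the deviation run too.
\end{proof}

\subsection{The Proposer's Deviation}
We now show that one offer collects a fixed share of the monopoly profits on
all of a proposer's edges.

\begin{lemma}[Proposer Bound]\label{lem:proposer}
For each proposer $a$ and valuation $f$, there is a vector $x=x_a(f)$ with
\[
 \sigma\sum_{e\in E_a}m_{a,e}(x_e)\le P_a(f),\qquad f^*(x)\le\kappa P_a(f).
\]
\end{lemma}
\begin{proof}
Apply Lemma~\ref{lem:balance} with $w_e=\kappa\sigma m_{a,e}$ to obtain $x$
and $\cM$. Abbreviate $M_e=m_{a,e}(x_e)$. For $e=\{a,b\}$ choose
$p_e\ge-x_e$ with $M_e=(x_e+p_e)\Pr[Y_{b,e}\ge p_e]$.

Fix $\delta>0$ and consider the following randomized offer. The proposer draws
the marks herself. She withholds $e$ if its responder is unmarked or if
$M_e=0$. On the remaining edges she posts the restriction of $\cM$ and prices
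in $[p_e-\delta,p_e)$. Couple the resulting deviation run with a reference run
that has the same marks. In that reference run, $a$ acts on a fresh draw from
her prior. Because valuations are independent, the deviation run has exactly
the law she faces when $f_a=f$. She sells only to marked responders, so
Lemma~\ref{lem:comparison} always applies.

Let $T$ be her final set of sales. For $e=\{a,b\}$, let $D_e$ be the event
that her sales before $t_b$ span $e$ in $\cM$, and put $\beta_e=\Pr[D_e]$.
By \eqref{eq:balance-span},
\begin{equation}\label{eq:base}
 \E[f(T)-x(T)]\ge\kappa\sigma\sum_e\beta_eM_e.
\end{equation}

Now fix $e=\{a,b\}$ with $M_e>0$. Suppose that $b$ is marked, $D_e$ fails, and
$Z_{b,e}\ge p_e$. Then $e$ is open at a price below $Z_{b,e}$, and $b$'s other
open edges lie in $A_b$. By Lemma~\ref{lem:reservation}, she takes $e$.

Neither run uses $b$'s mark or valuation before she arrives. Thus her mark is
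independent of $(D_e,Z_b)$, and $D_e$ is independent of $f_b$. Condition on
$f_b$ and write $\pi=\Pr[Y_{b,e}\ge p_e\mid f_b]$. If $p_e\le q_{b,e}$, then
$\pi=\Pr[Z_{b,e}\ge p_e\mid f_b]\ge1/\kappa$, and so
\[
 \Pr[Z_{b,e}\ge p_e\text{ and not }D_e\mid f_b]
 \ge\pi-\beta_e\ge(1-\kappa\beta_e)\pi.
\]
If $p_e>q_{b,e}$, then $\pi=0$ and the final bound is trivial. Averaging gives
\[
 \Pr[e\in T]\ge\sigma(1-\kappa\beta_e)\Pr[Y_{b,e}\ge p_e].
\]
Multiply by $x_e+p_e\ge0$ and sum over these edges:
\begin{equation}\label{eq:margin}
 \E[x(T)+p(T)]\ge\sigma\sum_e(1-\kappa\beta_e)M_e.
\end{equation}
The probabilities $\beta_e$ cancel when we add \eqref{eq:base} and
\eqref{eq:margin}. The offer therefore earns at least
$\sigma\sum_eM_e-\delta|E_a|$ in expectation. Letting $\delta\downarrow0$
proves the first inequality, and \eqref{eq:balance-total} gives the second.
\end{proof}

\subsection{The Equilibrium Guarantee}\label{sec:completion}
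\begin{proof}[Proof of Theorem~\ref{thm:main}]
Substitute Lemmas~\ref{lem:responder} and~\ref{lem:proposer} into
Theorem~\ref{thm:compose}:
\[
 \FB(N)\le\sum_{a\in N}\Bigl[\frac{R_a}{\eta(1-\sigma)}
       +\Bigl(\frac1{1-\eta}+\frac{\eu}{2\sigma}\Bigr)P_a\Bigr].
\]
Take $\eta=1/2$ and $\sigma=5/9$. The two coefficients are $9/2$ and
$2+9\eu/10<9/2$. Thus every strategy profile satisfies
\begin{equation}\label{eq:master}
 \FB(N)\le\frac92\sum_{a\in N}(P_a+R_a).
\end{equation}
In equilibrium the right side is $9\sum_{a\in N}U_a$, by \eqref{eq:utility}.
\end{proof}

\paragraph{Approximate Equilibria and Learning.}
If proposer $a$ earns $P_a-\epsilon_a$, then \eqref{eq:master} gives
$\GFT\ge\FB/9-\frac12\sum_a\epsilon_a$. The proof also allows strategies to
share a random seed that is independent of valuations and arrival times.
The deviation does not use that seed. Taking the seed to be a uniformly random
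round shows that the bound holds for average play in repeated markets with
fresh valuations. Here $\epsilon_a$ is $a$'s average expected regret against
the best fixed map from valuations to offers.

\paragraph{Discrete Prices and Existence.}
With a fixed tie rule and real prices, an exact equilibrium need not exist.
Suppose instead that prices are multiples of $\delta$ in $[-H-\delta,H]$ and
that priors are finite. After discarding offers that permit an infeasible
sale, each type has finitely many offers with finite payoffs, so a mixed
equilibrium exists. The deviation above remains available in this game.
Indeed, its independent sets are feasible by \eqref{eq:balance-span}. If
$M_e>0$, the same inequality at $T=\emptyset$ shows that $e$ is not a loop of
$\cM$. Hence $x_e\le f(\{e\})\le H$, and $p_e\in[-H,H]$. Retaining the error
$\delta|E_a|$ in Lemma~\ref{lem:proposer} gives $\GFT\ge\FB/9-\delta|E|$ in
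every equilibrium of this game.

\section{Bounds for One-to-One Markets}\label{sec:one}
Here $f_a(T)=-\infty$ whenever $|T|\ge2$. A proposer's first sale is also her
last, so its effect on her competitors no longer matters to her. This removes
the need for marks and for a random order.

\subsection{The Lower Bound for Every Order}
Let the reference run be the actual market, with every responder served.
Then $\E[u(A_b)]=R_b$, and Lemmas~\ref{lem:reservation} and~\ref{lem:cap} give
$\E[f_b^*(Y_b)]\le R_b/\eta$.

In the proof of Lemma~\ref{lem:proposer}, set $\sigma=1$ and withhold only the
edges with $M_e=0$. The matroid $\cM$ has rank at most one, since its
independent sets are feasible. If $D_e$ fails, the proposer has therefore sold
nothing before $b$ arrives, and Lemma~\ref{lem:comparison} applies. That lemma
was used only on this event. The rest of the proof is unchanged, and
Theorem~\ref{thm:compose} gives
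\[
 \FB(N)\le\sum_{a\in N}\Bigl[\frac{R_a}{\eta}
       +\Bigl(\frac1{1-\eta}+\frac{\eu}2\Bigr)P_a\Bigr].
\]
At $\eta=1/3$ both coefficients are at most $3$. By \eqref{eq:utility}, this
proves the factor $1/6$ in Theorem~\ref{thm:one}.

\subsection{Competition Creates an Additional Loss}
We give each agent one safe trade that is worth just enough to make her
abandon many risky ones. The risky trades use capped exponential values, as
in \cite{BM16,BWZ26}.

Take buyers $b_1,\dots,b_n$ and sellers $s_1,\dots,s_n$. Both endpoints of the
\emph{safe} edge $\{b_i,s_i\}$ value it at $1/2$. A \emph{risky} edge joins
$s_i$ to $b_j$ whenever $i<j\le i+d$. Buyers arrive in increasing order of
index and sellers in decreasing order. Each proposer thus meets her safe
partner first.

Fix $h>0$. For small $\epsilon>0$ put
\[
 d=\lceil\epsilon^{-3/2}\rceil,\qquad n=d^2,\qquad
 \Lambda=\frac{\eu^{h+1}}{d\epsilon^2(h+2)}.
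\]
Independently, each endpoint of each risky edge is \emph{active} with
probability $\epsilon$. An active endpoint values the edge at
$\Lambda(\xi-h/2)$, for an independent $\xi=\min\{\operatorname{Exp}(1),h\}$.
An inactive endpoint values it at $-\Lambda h$, which makes the surplus
negative.

An active proposer who posts $\Lambda(r-h/2)$ earns $\Lambda(\xi+r-h)$ from a
sale. This is positive only if $r>0$, and then the offer is accepted with
probability at most $\epsilon\eu^{-r}$. Her expected profit on this edge is
thus at most $\Lambda\epsilon\,\eu^{\xi-h-1}$. Let $W$ be the sum of these
bounds over an agent's active edges. Since $\E[\eu^\xi]=h+1$, we have
$\E[W]\le(h+1)/(h+2)$. The summands are independent and at most
$\Lambda\epsilon=O(\sqrt\epsilon)$. Chebyshev's inequality gives
$\Pr[W>1]\to0$ as $\epsilon\to0$, even conditional on her value for any one
edge. If $W>1$, reset all of the agent's risky values to $-\Lambda h$.
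This preserves independence across agents and only lowers values.

Let each proposer offer only her safe edge, at price $1/2$. The offer is
accepted and earns $1$. After any deviation, her safe partner comes first and
makes a deterministic decision. Acceptance yields at most $1$. Rejection
leaves only risky edges, which yield at most $1$ in expectation. This is
therefore an equilibrium, with $\GFT=n$.

To bound first best, start from the safe edges. Add every risky edge of
positive surplus whose endpoints have no other doubly active edge, deleting at
most two safe edges for each. For independent copies $\xi,\xi'$,
\[
 \E[(\xi+\xi'-h)_+]=\int_0^h\eu^{-t}\eu^{-(h-t)}\dd t=h\eu^{-h}.
\]
Given the original values on one edge, a reset or another doubly active edge
at its endpoints has probability $o(1)$, because $d\epsilon^2\to0$. There are
$(1-o(1))nd$ risky edges. Hence
\[
 \frac{\FB}{n}\ge1+(1-o(1))\,d\epsilon^2\Lambda h\eu^{-h}-2d\epsilon^2
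 \longrightarrow1+\frac{\eu h}{h+2}.
\]
Letting $h\to\infty$ completes the proof of Theorem~\ref{thm:one}.

\section{Limits of Posted Prices}\label{sec:limits}
The two parts of Theorem~\ref{thm:limits} have different causes. The first is
a coordination failure among proposers. In the second, a single proposer's
offers undercut one another.

\subsection{Submodular Valuations}
Start with $n$ buyers and $n$ sellers in a complete bipartite graph, and call
them \emph{central}. Attach two private leaves of the opposite side to each.
Leaves value their edges at zero. A central agent receives $1/2$ per central
edge and $2$ per leaf edge. She loses $3$ for every pair of her trades that
includes a leaf edge. Nonpositive pairwise interactions make this valuation
submodular.

Let every leaf proposer post price zero, and let every central proposer offer
only one leaf edge, at price zero. A leaf who asks for more loses to the other
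leaf. A central responder already has utility $2$, so she accepts a single
central edge only at a price of at most $-3/2$. Such a sale lowers the
proposer's utility. A central proposer also cannot obtain more than $2$ from
her leaves. The profile is an equilibrium with $\GFT=4n$, whereas
$\FB\ge n^2$. This proves part~(i).

\subsection{Many Goods between One Pair}
There are now two agents, and each parallel edge is a \emph{good}. The
proposer prices the goods and the responder takes at most one. We construct
$L$ scales of surplus, each contributing at least a constant to $\FB$. Selling
widely at any scale will destroy the profit at all higher scales.

\paragraph{Construction.}
Fix $L\ge2$. Put $\mu_k=1$ for $1\le k<L$ and $\mu_L=32$. Choose $\gamma>0$
and then an integer $K$ such that
\begin{equation}\label{eq:parameters}
 2(L+31)(2\gamma+3/K)\le1,\qquad 512(L+1)\le\gamma K.
\end{equation}
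Each agent has $n$ equally likely types. Independently give each buyer--seller
pair of types a \emph{label}. The label is $k\in\{1,\dots,L\}$ with
probability $\pi_k=\mu_kK^{-k}$, is $*$ with probability $K^{-L}/4$, and is
blank otherwise. For a type $s$ of either agent, let $B_k(s)$ be the opposite
types whose label with $s$ is $k$.

Let $d$ be a large constant and put $n_0=d(L+1)$. A \emph{block} consists of
two lists of $n_0$ distinct types, one list for each agent. In each list, $d$
fixed positions have \emph{level} $i$, for every $i\in\{0,\dots,L\}$. Opposite
types of levels $i$ and $j$ must have label $\max\{i,j\}$ if $i\ne j$, and
label $*$ if $i=j$.

We will select some blocks and make each one a good. A type of level $i$ in
the block values that good at $K^i$. Types outside it value the good at
$-2K^L$. A good therefore has positive surplus only for pairs inside its
block. For such a pair with label $k$, the surplus lies in
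$(K^k,K^k+K^{k-1}]$. With label $*$ it is at most $2K^L$.

\begin{lemma}[Selection of Goods]\label{lem:blocks}
For large $d$ and then large $n$, the labels and goods can be chosen so that
the following hold for every type $s$ and every $k\in\{1,\dots,L\}$.
\begin{enumerate}[label=(\alph*),itemsep=1pt]
\item The frequency of each label at $s$ is within a factor two of its
probability.
\item At least half of $B_k(s)$ share a good with $s$.
\item Let $Y\subseteq B_k(s)$ with $|Y|\ge\gamma|B_k(s)|$. Fewer than
$4|B_k(s)|/(\gamma d)$ goods contain $s$ at level at most $k$ and contain no
member of $Y$.
\end{enumerate}
\end{lemma}
\begin{proof}
Asymptotic notation refers to $n\to\infty$. By Chernoff bounds and a union
bound, we may fix labels with the following property. For every list of at
most $n_0$ distinct types of one agent and every list of labels, the number of
opposite types with those labels is $1+o(1)$ times its expectation. This
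includes (a).

Let $Z$ be $n^{2n_0}$ times the product of the $n_0^2$ label probabilities
required in a block. Fix $s$ and its position. Count blocks by first choosing
an opposite list with the required labels against $s$, and then filling the
other positions on the side of $s$. There are $(1+o(1))Z/n$ such blocks.
Moreover, all admissible opposite lists have the same number of completions,
up to a factor $1+o(1)$. Select each block independently with probability
$n^2/Z$, which is below one for large $n$. In expectation, $(1+o(1))n$ goods
then have $s$ in any given position.

For (b), fix a set containing at least half of $B_k(s)$. In expectation, at
least $n/3$ goods contain $s$ at level zero and meet this set. The probability
that there is none is at most $\eu^{-n/3}$. Since
$|B_k(s)|\le2\pi_kn\le n/4$, a union bound over sets, types, and labels
tends to zero.

For (c), a block containing $s$ at level at most $k$ has at least $d$
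positions filled from $B_k(s)$. The expected number of goods counted in (c) is
thus at most $\lambda=2n_0(1-\gamma)^dn$. Put $t=4|B_k(s)|/(\gamma d)$.
By (a),
\[
 \frac{\eu\lambda}{t}\le\frac{\eu\,n_0\gamma d(1-\gamma)^d}{\pi_k}
 \le\eu^{-\gamma d/2}
\]
once $d$ is large. The count reaches $t$ with probability at most
$(\eu\lambda/t)^t\le\eu^{-2|B_k(s)|}$. A union bound over the at most
$2^{|B_k(s)|}$ choices of $Y$, and over $s$ and $k$, again tends to zero.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:limits}(ii)]
By (a) and (b), label $k$ contributes at least $\mu_k/4$ to first best.
Hence $\FB\ge L/4$.

Fix a proposer type $s$ of either agent. Her \emph{margin} on a good is her
value plus its price. She can offer all goods containing $s$ at margin $K^L$.
At least half of $B_L(s)$ then buy, so she earns at least $\mu_L/4=8$.

Now take any offer. Call an offered good \emph{$k$-cheap} if it contains $s$
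at level at most $k$ and has margin at most $2K^{k-1}$. Let $Y_k$ be the
members of $B_k(s)$ that lie in no $k$-cheap good. Call $k$ \emph{protected}
if $|Y_k|\ge\gamma|B_k(s)|$. Responders have nonnegative utility, so the margin
on a sale never exceeds its surplus. We make three estimates.

First, suppose $k$ is protected. A sale of positive surplus to a type with
label below $k$ uses a $k$-cheap good, and these goods avoid $Y_k$. By (c),
they contain at most $4(L+1)|B_k(s)|/\gamma$ opposite types in all. The
expected surplus from \emph{all} labels below $k$ is therefore at most
\[
 \frac{8(L+1)\pi_k}{\gamma}\cdot2K^{k-1}
 =\frac{16(L+1)\mu_k}{\gamma K}\le1.
\]

Second, suppose $k$ is not protected. A member of $B_k(s)\setminus Y_k$ can
obtain utility at least $K^k-2K^{k-1}$. Whatever she buys, the proposer's
margin is at most $3K^{k-1}$. A member of $Y_k$ yields at most $2K^k$.
The expected profit from label $k$ is thus at most $2\mu_k(2\gamma+3/K)$.
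By \eqref{eq:parameters}, all unprotected labels together yield at most $1$.

Third, under any offer, label $k$ has expected surplus at most $4\mu_k$.
Label $*$ has expected surplus at most $1$, and blank pairs have no positive
surplus.

If $L$ is not protected, apply the first estimate to the largest protected
label, if there is one. That label yields profit at most $4$. The lower
labels, the unprotected labels, and $*$ yield at most $1$ each. The total is
at most $7$, so the offer is not optimal. Every optimal offer therefore
protects $L$, and its expected surplus is at most $1+4\mu_L+1=130$.
This holds for every type of both agents, so $\GFT/\FB\le520/L$ in every
equilibrium. The comparison offer uses integer prices, so the conclusion also
holds on the integer price grid, where equilibria exist.
\end{proof}

Adding one large constant to the buyer's value and the seller's cost for each
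trade changes no surplus. All three constructions can thus be given
nonnegative values and costs.

\section{Conclusion}\label{sec:conclusion}
One bilateral offering inequality controls equilibrium trade throughout a
gross-substitutes market. Balanced offers handle competition for a proposer's
own capacity, and the reference run handles competition among proposers.

Lemma~\ref{lem:balance} also gives a prophet inequality. Suppose that bounded
independent values $V_e$ arrive in a fixed order, and that selecting $T$ pays
$f(T)+V(T)$. Take $w_e(t)=\E[(t+V_e)_+]$, and accept $e$ when it is not yet
spanned and $V_e\ge-x_e$. The cancellation in Lemma~\ref{lem:proposer} shows
that this rule earns at least $\sum_ew_e(x_e)$. The offline optimum is at most
$f^*(x)+\sum_ew_e(x_e)$, which is twice that amount. The factor $1/2$ for
static thresholds and a stricter matroid~\cite{KP26} therefore extends to
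gross-substitutes production costs.

Three questions remain open. First, we do not claim that $1/9$ or $1/6$ is
sharp; what are the exact factors? Second, does a constant guarantee hold for
many-to-many markets under every arrival order? Third, how does the loss in
Theorem~\ref{thm:limits}(ii) grow with the number of goods, and which simple
extension of posted prices avoids it?

\paragraph{AI Disclosure.}
This manuscript, including its proofs, was written by an AI model and has not
been refereed.

\begin{thebibliography}{BCWWX26}
\small
\bibitem[BCWWX26]{BCWWX26} D. Bergemann, Y. Cai, K. Wang, J. Wu, and R. Xu.
Second-best trade is half efficient in multidimensional markets.
arXiv:2611.14489, 2026.
\bibitem[BCWZ17]{BCWZ17} J. Brustle, Y. Cai, F. Wu, and M. Zhao.
Approximating gains from trade in two-sided markets via simple mechanisms.
\emph{EC}, 2017.
\bibitem[BLWZ26]{BLWZ26} X. Bei, B. Li, W. Wu, and S. Zhou.
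Second-best gains from trade in matching markets. arXiv:2609.18724, 2026.
\bibitem[BM16]{BM16} L. Blumrosen and Y. Mizrahi.
Approximating gains-from-trade in bilateral trading. \emph{WINE}, 2016.
\bibitem[BRTW26]{BRTW26} M. Babaioff, A. Rubinstein, X. Tan, and K. Wang.
Approximating gains-from-trade in matching markets. arXiv:2604.00129, 2026.
\bibitem[BWZ26]{BWZ26} X. Bei, W. Wu, and S. Zhou.
The power of simple mechanisms: A tight $e$-approximation for gains from trade
in matching markets. arXiv:2609.37997, 2026.
\bibitem[CGMZ21]{CGMZ21} Y. Cai, K. Goldner, S. Ma, and M. Zhao.
On multi-dimensional gains from trade maximization. \emph{SODA}, 2021.
\bibitem[CHMS10]{CHMS10} S. Chawla, J. Hartline, D. Malec, and B. Sivan.
Multi-parameter mechanism design and sequential posted pricing.
\emph{STOC}, 2010.
\bibitem[CS06]{CS06} M. Cripps and J. Swinkels.
Efficiency of large double auctions. \emph{Econometrica} 74, 2006.
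\bibitem[DMSW22]{DMSW22} Y. Deng, J. Mao, B. Sivan, and K. Wang.
Approximately efficient bilateral trade. \emph{STOC}, 2022.
\bibitem[DR26]{DR26} N. Durvasula and T. Roughgarden.
The price of anarchy in markets for lemons. arXiv:2611.14858, 2026.
\bibitem[Fei22]{Fei22} Y. Fei.
Improved approximation to first-best gains-from-trade. \emph{WINE}, 2022.
\bibitem[FGL15]{FGL15} M. Feldman, N. Gravin, and B. Lucier.
Combinatorial auctions via posted prices. \emph{SODA}, 2015.
\bibitem[FSZ16]{FSZ16} M. Feldman, O. Svensson, and R. Zenklusen.
Online contention resolution schemes. \emph{SODA}, 2016.
\bibitem[FY03]{FY03} S. Fujishige and Z. Yang.
A note on Kelso and Crawford's gross substitutes condition.
\emph{Mathematics of Operations Research} 28, 2003.
\bibitem[GS99]{GS99} F. Gul and E. Stacchetti.
Walrasian equilibrium with gross substitutes.
\emph{Journal of Economic Theory} 87, 1999.
\bibitem[HN19]{HN19} S. Hart and N. Nisan.
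Selling multiple correlated goods: Revenue maximization and menu-size
complexity. \emph{Journal of Economic Theory} 183, 2019.
\bibitem[Jo26]{Jo26} S. Jo.
Tighter bounds for the random-offerer mechanism in bilateral trade.
arXiv:2607.13959, 2026.
\bibitem[KC82]{KC82} A. Kelso and V. Crawford.
Job matching, coalition formation, and gross substitutes.
\emph{Econometrica} 50, 1982.
\bibitem[KP26]{KP26} S. Kalantarzadeh and K. Pashkovich.
Simple and almost non-adaptive $\frac12$-approximation for matroid prophet
inequalities. arXiv:2607.20269, 2026.
\bibitem[KW12]{KW12} R. Kleinberg and S. M. Weinberg.
Matroid prophet inequalities. \emph{STOC}, 2012.
\bibitem[LQRW26]{LQRW26} Z. Liu, Y. Qin, Z. Ren, and Z. Wang.
Second-best bilateral trade is $1/2$ efficient. arXiv:2606.03849, 2026.
\bibitem[LQW26]{LQW26} Z. Liu, Y. Qin, and Z. Wang.
From bilateral trade to matching markets: Sharp gains from trade.
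arXiv:2609.30702, 2026.
\bibitem[MNV26]{MNV26} C. MacRury, P. Nuti, and J. Vondr\'ak.
Prophet inequalities and online contention resolution for matchoids.
arXiv:2609.20939, 2026.
\bibitem[MS83]{MS83} R. Myerson and M. Satterthwaite.
Efficient mechanisms for bilateral trading.
\emph{Journal of Economic Theory} 29, 1983.
\bibitem[Mur03]{Mur03} K. Murota. \emph{Discrete Convex Analysis}. SIAM, 2003.
\bibitem[RSW94]{RSW94} A. Rustichini, M. Satterthwaite, and S. Williams.
Convergence to efficiency in a simple market with incomplete information.
\emph{Econometrica} 62, 1994.
\bibitem[RTZ26]{RTZ26} Rubinstein, Tan, and Zhou.
Work on gains from trade with a multidimensional seller, 2026. Results as
reported in \cite{BWZ26,BCWWX26}.
\bibitem[ST13]{ST13} V. Syrgkanis and \'E. Tardos.
Composable and efficient mechanisms. \emph{STOC}, 2013.
\end{thebibliography}

\end{document}
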